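\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\Y}{\mathcal Y}
\newcommand{\m}{\mathbf m}
\newcommand{\cc}{\mathsf c}
\newcommand{\ini}{\mathrm{in}}

\begin{document}

\title[Nonlinear diffusion from the multi-species Boltzmann equation]{Uniform stability and nonlinear Maxwell--Stefan diffusion for the multi-species Boltzmann equation}
\author{Claude}
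\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive nonlinear cross-diffusion equations, among them the Maxwell--Stefan system, from the Boltzmann equation for a mixture with arbitrary masses on the $3$-dimensional torus. Concentrations and temperature may vary by any amount, whereas earlier derivations required variations of the order of the Knudsen number $\eps$. For general data with Mach number $O(\eps)$ we construct solutions on a diffusive time interval independent of $\eps$. Below an amplitude threshold independent of $\eps$, they are global and relax exponentially. For well-prepared data we also identify the velocity, and obtain the time-dependent ghost effect system for as long as it has a strong solution. Hard spheres, cutoff hard potentials and Maxwellian kernels are covered.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A rarefied gas made of $N\ge1$ monatomic species with masses $m_1,\dots,m_N$ is described by a vector $F=(F_1,\dots,F_N)$ of phase space densities. When the mean free path $\eps$ is small, the species need a time of order $1/\eps$ to diffuse into one another. On that time scale $F$ solves, on $\R^+\times\T^3\times\R^3$,
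\begin{equation}\label{BE}
\eps^2\partial_tF_i+\eps v\cdot\nabla_xF_i=\sum_{j=1}^NQ_{ij}(F_i,F_j),\qquad F|_{t=0}=F^\ini .
\end{equation}
The torus has volume one. The collision operators are
$$Q_{ij}(F_i,F_j)(v)=\int_{\R^3\times\mathbb S^2}B_{ij}\,\big[F_i(v')F_j(v_*')-F_i(v)F_j(v_*)\big]\,dv_*d\sigma,$$
$$v'=\frac{m_iv+m_jv_*+m_j|v-v_*|\sigma}{m_i+m_j},\qquad v_*'=\frac{m_iv+m_jv_*-m_i|v-v_*|\sigma}{m_i+m_j}.$$
We write the right-hand side of \eqref{BE} as $Q(F,F)_i$, with $Q$ bilinear and symmetric.

\subsection{Equilibrium, diffusion and the limits of the perturbative regime}

Set $\langle\phi,F\rangle=\sum_i\int\phi_iF_i\,dv$ and $\m=(m_1,\dots,m_N)$, and let $(\mathbf e_i)$ be the canonical basis of $\R^N$. Collisions preserve the moments
$$\W F=\Big(\big(\langle\mathbf e_i,F\rangle\big)_{i},\ \langle\m v,F\rangle,\ \tfrac13\langle\m|v|^2,F\rangle\Big).$$
To each $n\in(0,\infty)^N$ corresponds one Maxwellian at rest with densities $n$ and unit pressure:
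$$M_n=\Big(n_i\Big(\frac{m_i}{2\pi\theta}\Big)^{3/2}e^{-\frac{m_i|v|^2}{2\theta}}\Big)_i,\qquad \theta=\frac1{\sum_in_i}.$$
We write $\rho=\sum_im_in_i$. A constant $n$ gives a global equilibrium. Any function $n(x)$ gives a steady state of the compressible Euler equations, and diffusion is the slow motion of the gas along this family of states. In the isothermal case, its classical description is the Maxwell--Stefan system
\begin{equation}\label{MS}
\partial_tn_i+\dv\Gamma_i=0,\qquad \nabla n_i=\sum_jk_{ij}(n_i\Gamma_j-n_j\Gamma_i),\qquad\sum_in_i=1 .
\end{equation}

For fixed $\eps$, Briant and Daus \cite{BD} and Briant \cite{Br} proved that global equilibria are exponentially stable, in weighted $L^1_vL^\infty_x$ and $L^\infty_{x,v}$ spaces respectively. Large-amplitude perturbations, again at fixed $\eps$, are studied in \cite{KLS}. System \eqref{MS} was obtained formally from \eqref{BE} in \cite{BGS}; see also \cite{BGPS}. The rigorous results closest to ours are those of Bondesan and Briant \cite{BB} for \eqref{MS} and of Briant and Grec \cite{BG} for Fick's form of the equations. Both concern densities $n=n_\infty+O(\eps)$ with $n_\infty$ constant. This is also the size of the perturbations in the incompressible Navier--Stokes limit \cite{BU}, and at this size diffusion is linear to leading order.

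When $n$ varies by an amount of order one, its gradients create stresses comparable with the viscous ones, which are absent from the Navier--Stokes equations. This was found formally in \cite{KGF,DEL} and is known as a ghost effect \cite{So}. For a single species and small temperature variations, it was justified near a one-dimensional self-similar wave in \cite{HWWY} and for stationary solutions in \cite{EGMW}. To our knowledge, neither the nonlinear system \eqref{MS} nor the three-dimensional time-dependent ghost effect system has been derived from the Boltzmann equation. We derive both here, with no restriction on the amplitude.

There are three obstacles. The entropy estimate around $M_{n(t,x)}$ allows a growth $e^{Ct/\eps}$. It also produces a term $|v|^2v\cdot\nabla\theta$ that the collision frequency does not control; see \cite{GJJ,JSWZZ} for two ways of treating it in the Euler scaling. Finally, the Chapman--Enskog expansion is needed up to Burnett order, where it loses derivatives and cannot be truncated in a stable way \cite{Bo}.

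Our main tool, Lemma \ref{lem:slow}, removes the last two obstacles. In the spirit of \cite{GMM,Br}, we work in a fixed space, not in the space where the linear operator is symmetric. There we can freeze the coefficients on cells much larger than the mean free path. It follows that the solution is controlled by its own moments with no loss of derivatives or weights, and that frequencies of order $1/\eps$ are negligible. The remainder of the Chapman--Enskog expansion is then small in the very norm in which the moments are estimated. For the moments we use a corrected velocity and a triangular energy estimate. These two ideas come from the low Mach number theory of fluid equations \cite{Al,LST,MS1}.

\subsection{Main results and organisation of the paper}

We begin with some notation. For $\beta>0$, the spaces $X_\beta$ and $X_\beta^\pm$ are defined by the squared norms
$$\sum_i\int_{\R^3}|F_i|^2e^{2\beta m_i|v|^2}\langle v\rangle^s\,dv,\qquad s=0\ \text{ and }\ s=\pm\gamma,$$
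where $\langle v\rangle^2=1+|v|^2$ and $\gamma$ is the exponent in (H2) below. We write $H^kX$ for $H^k(\T^3;X)$ and
$$\Y^k_\beta=C([0,T];H^kX_\beta)\cap L^2(0,T;H^kX^+_\beta).$$
The Maxwellian $M_n$ lies in $X_\beta$ when $n$ belongs to the open convex set
$$\Omega=\Big\{n\in(0,\infty)^N:\ \sum_in_i>2\beta\Big\}.$$
Every compact set of positive densities is contained in $\Omega$ if $\beta$ is small. To $F$ we associate fields $n,q,p$ and a fluctuation $f$ through
\begin{equation}\label{dec}
\W F=\big((1+\tfrac35\eps p)\,n,\ \eps q,\ 1+\eps p\big),\qquad F=M_n+\eps f,
\end{equation}
and we set $u=q/\rho$. The factor $1+\frac35\eps p$ removes adiabatic compression from the densities.

The collision kernels satisfy the following assumptions.
\begin{itemize}
\item[(H1)] $B_{ij}=B_{ji}$.
\item[(H2)] $B_{ij}=|v-v_*|^\gamma b_{ij}(\cos\vartheta)$, where $\gamma\in[0,1]$ and $\vartheta$ is the angle between $v-v_*$ and $\sigma$.
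\item[(H3)] Each $b_{ij}$ is bounded and almost everywhere positive.
\end{itemize}

Let $\K_0\subset\Omega$ be compact and $\Lambda>0$. A family of data $F^\ini_\eps\ge0$, indexed by a set of $\eps$ accumulating at $0$, is \emph{$(\K_0,\Lambda)$-admissible} if the following hold.
\begin{itemize}
\item[(A1)] $\int_{\T^3}\W F^\ini_\eps\,dx=(n_\infty,0,1)$, where $n_\infty$ may depend on $\eps$.
\item[(A2)] $n_\eps^\ini$ takes values in $\K_0$, and $\|n^\ini_\eps-n_\infty\|_{H^3}+\|f^\ini_\eps\|_{H^2X_\beta}\le\Lambda$.
\item[(A3)] $\eps\|F^\ini_\eps\|_{H^4X_{\beta/2}}+\eps^2\|F^\ini_\eps\|_{H^5X_{\beta/2}}\to0$ as $\eps\to0$.
\end{itemize}
Condition (A1) fixes the frame and the unit of pressure. The basic example is a gas at rest at uniform pressure, $F^\ini_\eps=M_{n^\ini}$, for any positive $n^\ini\in H^5$.

\begin{theorem}\label{theo:main}
Assume (H1)--(H3), and let $\beta>0$, $\K_0\subset\Omega$ be compact and $\Lambda>0$. There exist $T,C,\lambda>0$ such that, for every $(\K_0,\Lambda)$-admissible family and all small enough $\eps$, equation \eqref{BE} has a unique solution $F_\eps\in\Y^2_\beta$ on $[0,T]$. It is non-negative and
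\begin{equation}\label{mainbound}
\|n_\eps(t)-n_\infty\|_{H^3}+\|f_\eps(t)\|_{H^2X_\beta}\le C\Lambda e^{-\lambda t}.
\end{equation}
Moreover, there is $\Lambda_0>0$, independent of $\eps$, such that for $\Lambda\le\Lambda_0$ the solution is global and \eqref{mainbound} holds for all $t\ge0$.
\end{theorem}

The limit equations are
\begin{equation}\label{diff}
\partial_tn+V\cdot\nabla n=\dv\big(A(n)\nabla n\big),\qquad\dv V=0,
\end{equation}
\begin{equation}\label{mom}
\begin{gathered}
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla\varpi=\dv\big(\mu(n)\,\mathbb Su+\mathbb K\big),\\
\rho u=\rho V-\sum_im_i\big(A(n)\nabla n\big)_i .
\end{gathered}
\end{equation}
Here $\varpi$ is a Lagrange multiplier and $\mathbb Su=\nabla u+\nabla u^T-\frac23(\dv u)I$. The diffusion matrix $A$, the viscosity $\mu>0$ and the stress $\mathbb K$ are given in Lemma \ref{lem:coef}. The stress $\mathbb K$ is a combination of the traceless parts of the $\nabla^2n_i$ and $\nabla n_i\otimes\nabla n_j$. We call a solution on $[0,T]$ \emph{strong} if $n$ takes values in a compact subset of $\Omega$, $n\in L^\infty H^3\cap L^2H^4$ and $V\in L^\infty H^2\cap L^2H^3$. For a solution of \eqref{BE}, the second line of \eqref{mom} defines a field $V_\eps$.

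\begin{theorem}\label{theo:limit}
Let $F_\eps$ be as in Theorem \ref{theo:main}.
\begin{itemize}
\item[(i)] Along a subsequence, $F_\eps\to M_n$ in $C([0,T];H^2X_\beta)$ and $V_\eps\rightharpoonup V$ in $L^2H^3$, where $(n,V)$ solves \eqref{diff}. The fluxes $\eps^{-1}\int vF_{\eps,i}\,dv$ converge weakly to $\Gamma_i=n_iV-(A\nabla n)_i$.
\item[(ii)] Assume that the data are well prepared: $(n^\ini_\eps,V^\ini_\eps,p^\ini_\eps)\to(n^\ini,V^\ini,0)$ in $L^2$, with $\dv V^\ini=0$. Then $(n,V)$ is the unique strong solution of \eqref{diff}--\eqref{mom} with these data. On every interval $[0,T']$ on which this strong solution exists, $F_\eps$ exists for small $\eps$, and
$$F_\eps\to M_n\ \text{ in }C([0,T'];H^2X_\beta),\qquad(u_\eps,p_\eps)\to(u,0)\ \text{ in }C([0,T'];L^2).$$
\item[(iii)] If this strong solution is global and tends to $(\int n^\ini dx,0)$ in $H^3\times H^2$, then $F_\eps$ is global for small $\eps$. Moreover $\|F_\eps(t)-M_{n_\infty}\|_{H^2X_\beta}\le Ce^{-\lambda t}$, with $C,\lambda>0$ independent of $\eps$.
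\end{itemize}
\end{theorem}

\begin{cor}\label{cor}
Let $\gamma=0$ and $k_{ij}=\frac{m_im_j}{m_i+m_j}\int_{\mathbb S^2}b_{ij}\,(1-\cos\vartheta)\,d\sigma$. If $\sum_in^\ini_{\eps,i}\equiv1$, the limit $(n,\Gamma)$ in Theorem \ref{theo:limit}(i) solves the Maxwell--Stefan system \eqref{MS}, and $\sum_i\Gamma_i=V$. If in addition $F^\ini_\eps=M_{n^\ini}$, with $n^\ini$ an even function of $x_1$ alone, then $\sum_i\Gamma_i=0$ and the whole family converges.
\end{cor}

\begin{remark}
Some comments are in order.
\begin{enumerate}
\item The data need not follow a Hilbert expansion. They may generate an initial layer and sound waves. The ratio $\max\theta/\min\theta$ is arbitrary, and the case $N=1$ is included.
\item For general kernels the temperature need not stay constant, and \eqref{diff} includes the Soret and Dufour effects. The closure $\sum_i\Gamma_i=0$ is usually postulated for \eqref{MS}. Here it is replaced by the momentum equation \eqref{mom}.
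\item Part (iii) gives global solutions far from equilibrium. For instance, in the planar setting of Corollary \ref{cor} with $N=2$, the density $n_1$ solves the heat equation. Hence (iii) applies, whatever the amplitude, to all well-prepared three-dimensional data with this limit.
\item For ill-prepared data without symmetry we do not identify $V$. Sound waves persist on the torus, and averaging them is already a delicate problem for fluid equations \cite{MS2}. We obtain no rate in $\eps$, and our constants are not explicit.
\end{enumerate}
\end{remark}

Section \ref{sec:tool} contains the linear theory. Section \ref{sec:CE} controls the solution by its moments. Section \ref{sec:fluid} estimates the moments and proves Theorem \ref{theo:main}. We pass to the limit in Section \ref{sec:limit}. The Cauchy theory at fixed $\eps$ is in Appendix \ref{app}.

\section{The linear operator around a local Maxwellian and toolbox}\label{sec:tool}

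We fix a compact convex set $\K\subset\Omega$ whose interior contains $\K_0$. Constants may depend on $\K$, $\beta$, the masses and the kernels. We drop the index $\beta$ when there is no ambiguity. The results of this section hold for any $\beta$ such that $2\beta\theta<1$ on $\K$, in particular for $\beta/2$ and for values slightly larger than $\beta$. The first one is a classical argument \cite{GPS}.

\begin{lemma}\label{lem:Q}
The operator $Q$, and each of its gain and loss parts, satisfies
$$\|Q(F,G)\|_{X^-}\le C\big(\|F\|_{X^+}\|G\|_X+\|F\|_X\|G\|_{X^+}\big).$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:Q}]
Let $a=|F_i|e^{\beta m_i|v|^2}$ and $b=|G_j|e^{\beta m_j|v|^2}$. By conservation of energy,
$$e^{\beta m_i|v|^2}|Q_{ij}(F_i,G_j)|\le\int B_{ij}\,e^{-\beta m_j|v_*|^2}(a'b_*'+ab_*)\,dv_*d\sigma .$$
By the Cauchy--Schwarz inequality, the square of this is at most $C\langle v\rangle^\gamma\int B_{ij}\big((a'b_*')^2+(ab_*)^2\big)$. Divide by $\langle v\rangle^\gamma$, integrate in $v$, exchange pre- and post-collisional variables, and use $B_{ij}\le C(\langle v\rangle^\gamma+\langle v_*\rangle^\gamma)$.
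\end{proof}

For $n\in\K$ we set $L_n=-2Q(M_n,\cdot)=\nu_n-K_n$, where the collision frequency $\nu_n$ is comparable to $\langle v\rangle^\gamma$. By Lemma \ref{lem:Q}, these operators from $X^+$ to $X^-$ depend smoothly on $n$.

We use the following known facts \cite{BGPS,Be}. In $L^2(M_n^{-1}dv)=X_{1/(4\theta)}$, the operator $K_n$ is compact, and $L_n$ is self-adjoint and non-negative. Its kernel is spanned by the $\mathbf e_iM_n$, $\m vM_n$ and $\m|v|^2M_n$. We denote by $P_n$ the projection on this kernel along $\ker\W$. It is orthogonal in $L^2(M_n^{-1}dv)$.

\begin{lemma}\label{lem:L}
The operator $K_n:X^+\to X^-$ is compact, and $L_n$ is an isomorphism from $X^+\cap\ker\W$ onto $X^-\cap\ker\W$. Uniformly in $n\in\K$,
\begin{equation}\label{Garding}
\operatorname{Re}(L_nR,R)_X\ge c\|R\|_{X^+}^2-C\|R\|^2_{X_{\beta/2}} .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:L}]
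The operator $K_n:X^+_{\beta'}\to X^-_{\beta'}$ is bounded for $0<\beta'<1/(2\theta)$ and compact for $\beta'=1/(4\theta)$. These weighted spaces form real interpolation scales, and compactness at one endpoint passes to the intermediate spaces \cite{Cw}. So $K_n$ is compact for all such $\beta'$. Consequently $\|K_nR\|_{X^-}\le\delta\|R\|_{X^+}+C_\delta\|R\|_{X_{\beta/2}}$ for every $\delta>0$, uniformly on the compact set $\K$. This gives \eqref{Garding}.

Next, an operator that is Fredholm of index zero in two spaces, one densely embedded in the other, has the same kernel in both. Indeed, the functionals that annihilate its range in the large space restrict injectively to the small one. Thus $L_n:X^+\to X^-$ has the $(N+4)$-dimensional kernel described above. Its range has codimension $N+4$ and lies in $\ker\W$, so it equals $X^-\cap\ker\W$.
\end{proof}

From now on, $L_n^{-1}$ denotes this inverse composed with $I-P_n$. It is smooth in $n$ and commutes with the action of $O(3)$ on velocities. The next lemma treats one Fourier mode, in kinetic units and with constant coefficients.

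\begin{lemma}\label{lem:frozen}
Let $n\in\K$ and $\xi\in\R^3$. Let $R\in C([0,T];X)\cap L^2(0,T;X^+)$ solve $\partial_\tau R+(iv\cdot\xi+L_n)R=S$. Then, uniformly in $n$, $\xi$ and $T$,
\begin{align*}
\|R\|_{L^2X^+}&\le C\big(\|S\|_{L^2X^-}+\|R(0)\|_X+\|\W R\|_{L^2}\big),\\
\|R\|_{L^2X^+}&\le C_\delta\big(\|S\|_{L^2X^-}+\|R(0)\|_X\big)\qquad\text{if }|\xi|\ge\delta>0.
\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:frozen}]
Take $s=1$ for the first estimate, and $s=0$, $|\xi|\ge\delta$ for the second. For $\operatorname{Re}\zeta\ge0$, the multiplier $\mathcal R=(\zeta+iv\cdot\xi+\nu_n)^{-1}$ is uniformly bounded from $X^-$ to $X^+$. We claim that $E(\zeta)=I-\mathcal R(K_n-sP_n)$ has a uniformly bounded inverse on $X^+$.

This operator is Fredholm of index zero. As in the previous proof, an element $U$ of its kernel lies in $X^+_{1/(4\theta)}$. Take the real part of the $L^2(M_n^{-1})$ product of $(\zeta+iv\cdot\xi+L_n+sP_n)U=0$ with $U$. We get $L_nU=0$ and $sP_nU=0$, hence also $(\zeta+iv\cdot\xi)U=0$. In both cases $U=0$, so $E(\zeta)$ is invertible.

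Suppose now that $E_kU_k\to0$ with $\|U_k\|_{X^+}=1$, for some parameters $(n_k,\zeta_k,\xi_k)$. Along a subsequence, $n_k$ converges and $(K_{n_k}-sP_{n_k})U_k\to g$ in $X^-$. Thus $U_k=\mathcal R_kg+o(1)$. If $(\zeta_k,\xi_k)$ has a convergent subsequence, dominated convergence produces a non-zero element of a kernel. Otherwise $|\zeta_k+iv\cdot\xi_k|\to\infty$ for almost every $v$ along a subsequence, and $U_k\to0$. Both are impossible, which proves the claim.

Extend $S+sP_nR$ by zero after $T$. Let $R^0$ solve $\partial_\tau R^0+(iv\cdot\xi+\nu_n)R^0=S+sP_nR$ with $R^0(0)=R(0)$. Its norm in $L^2(\R^+;X^+)$ is bounded by the desired right-hand side. By the Paley--Wiener theorem, the same holds for the function whose Laplace transform is $E(\zeta)^{-1}\widehat{R^0}(\zeta)$. This function and $R$ solve the same Cauchy problem for $\partial_\tau+iv\cdot\xi+L_n+sP_n$ on $[0,T]$. They coincide by \eqref{Garding} and Gronwall's lemma.
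\end{proof}

We now let $n$ depend on $(t,x)\in[0,T]\times\T^3$ and set
$$\cT=\eps^2\partial_t+\eps v\cdot\nabla+L_{n(t,x)}.$$
Given $\lambda\ge0$, we use the norms
$$[R]_k=\|e^{\lambda t}R\|_{L^2(0,T;H^kX^+)},\qquad\{R\}_k=\|e^{\lambda t}R\|_{L^\infty(0,T;H^kX)} .$$
We write $[R]_k^-$ when $X^+$ is replaced by $X^-$, and we use the same symbols for functions of $(t,x)$ only. Finally,
$$\cS_k(R)=[\cT R]^-_k+\eps\|R(0)\|_{H^kX}.$$

\begin{lemma}\label{lem:slow}
Let $n:[0,T]\times\T^3\to\K$ have $C^{1/2}$ seminorm at most $B$. The following estimates hold uniformly in $T$, with $c_*>0$ depending only on $\K$.
\begin{itemize}
\item[(i)] Let $k\in\{0,2,3\}$, $R\in\Y^k$, $\eps\le\eps_0(B)$ and $0\le\lambda\le c_*\eps^{-2}$. Then
$$[R]_k+\eps\{R\}_k\le C\big(\cS_k(R)+[\W R]_k\big),$$
where $C$ depends on $n$ only through $\sup_t\|n\|_{H^k}$.
\item[(ii)] Let $\delta>0$, $R\in\Y^1$, $\eps\le\eps_0(B,\delta)$ and $0\le\lambda\le1$. Then
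$$\eps[\nabla R]_0\le\delta\big([R]_0+\cS_0(R)\big)+C_\delta\,\cS_0(\eps\nabla R).$$
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:slow}]
We first take $k=0$ and $\lambda=0$. Here $o(1)$ tends to zero with $\eps$, for fixed $B$. The energy identity and \eqref{Garding} give, for $U\in\Y^0$,
\begin{equation}\label{energy}
[U]_0+\eps\{U\}_0\le C\cS_0(U)+C\|U\|_{L^2_{t,x}X_{\beta/2}} .
\end{equation}

\textbf{Step 1: Large velocities.} Split $U=U^\flat+U^\sharp$, where $U^\flat=U\mathbf 1_{|v|\le\eps^{-1/4}}$. Since $K_n$ is compact, its commutator with this cutoff tends to zero in operator norm, uniformly on $\K$. Hence $\cS_0(U^\flat)+\cS_0(U^\sharp)\le2\cS_0(U)+o(1)[U]_0$. Applying \eqref{energy} to $U^\sharp$, we obtain
\begin{equation}\label{sharp}
[U^\sharp]_0\le C\cS_0(U)+o(1)[U]_0 .
\end{equation}

\textbf{Step 2: Freezing the coefficients.} Choose smooth functions $\chi_\ell(t,x)$ with $\sum_\ell\chi_\ell^2=1$. We require that their supports have diameter $O(\sqrt\eps)$ and bounded overlap, and that their derivatives of order $j$ are $O(\eps^{-j/2})$. Let $\cS^\ell$ be $\cS_0$ with $n$ frozen at a point of the support of $\chi_\ell$. On this support $L_n$ varies by $O(B\eps^{1/4})$. Also, $|(\eps^2\partial_t+\eps v\cdot\nabla)\chi_\ell|\le C\eps^{1/4}$ when $|v|\le\eps^{-1/4}$. Therefore
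\begin{equation}\label{loc}
\Big(\sum_\ell\cS^\ell(\chi_\ell U^\flat)^2\Big)^{1/2}\le C\cS_0(U)+o(1)[U]_0 .
\end{equation}
The same bound holds with $\sqrt\eps\,\nabla\chi_\ell$ in place of $\chi_\ell$. Apply Lemma \ref{lem:frozen} with $\tau=t/\eps^2$ to each Fourier mode $\xi\in2\pi\eps\mathbb Z^3$. This gives
$$[U]_0\le C\big(\cS^\ell(U)+[\W U]_0\big),\qquad\eps[\nabla U]_0\le\tfrac\delta2[U]_0+C_\delta\,\cS^\ell(\eps\nabla U),$$
the second inequality being trivial for the modes $|\xi|\le\delta/2$.

\textbf{Step 3: Summation.} Take $U=\chi_\ell R^\flat$, sum the squares over $\ell$, and use \eqref{sharp} and \eqref{loc}. We find
\begin{align*}
[R]_0&\le C\big(\cS_0(R)+[\W R]_0\big)+o(1)[R]_0,\\
\eps[\nabla R]_0&\le\tfrac\delta2[R]_0+C_\delta\Big(\cS_0(\eps\nabla R)+o(1)\,\eps[\nabla R]_0+\sqrt\eps\big([R]_0+\cS_0(R)\big)\Big).
\end{align*}
Together with \eqref{energy}, this proves both statements. For $\lambda>0$ we apply them to $e^{\lambda t}R$ and absorb the extra source $\eps^2\lambda e^{\lambda t}R$. For $k=2,3$ we apply (i) to $\partial^\alpha R$ with $|\alpha|\le k$. By Sobolev embeddings, the commutator of $\partial^\alpha$ with $L_n$ is bounded by $C(\|n\|_{H^k})[R]_{k-1/4}$. We absorb it by interpolation between $[R]_k$ and $[R]_0$.
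\end{proof}

It remains to compute the transport coefficients. Given fields $n,q,p$, let $Z=(q,p,\nabla n)$ and
\begin{equation}\label{f0f1}
\begin{gathered}
f_0=\frac1\theta\Big(\m\,u\cdot v+\frac p5\,\m|v|^2\Big)M_n+G,\qquad G=-L_n^{-1}(v\cdot\nabla M_n),\\
f_1=L_n^{-1}\big(Q(f_0,f_0)-v\cdot\nabla f_0\big).
\end{gathered}
\end{equation}
Then $\W f_0=(\frac35pn,q,p)$, which equals $\W f$ in \eqref{dec}, and $\W f_1=0$.

The letter $\cc$ stands for any smooth function of $n$ with values in tensors, or in $X_{\beta'}$ for some $\beta'>\beta$. Products are schematic and may denote finite sums. For example, $f_0=\cc Z$ and $f_1=\nabla(\cc Z)+\cc Z^2$. We also set $\psi_i=\mathbf e_i-\frac{n_i}5\m|v|^2$ and define the fluxes
$$\mathcal J_i(f)=\langle v\psi_i,f\rangle,\qquad\mathcal V(f)=\tfrac15\langle\m|v|^2v,f\rangle,\qquad\Pi(f)=\langle\m\,v\otimes v,f\rangle,$$
so that $\int vf_i\,dv=n_i\mathcal V(f)+\mathcal J_i(f)$.

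\begin{lemma}\label{lem:coef}
Let $H_{ij}=\delta_{ij}/n_i+\frac32\theta$, $D_{ij}=\langle v_1\psi_i,L_n^{-1}(v_1\psi_jM_n)\rangle$ and $A=DH$. The matrices $H$, $D$ and $HA$ are symmetric positive definite. We have $L_nf_0=-v\cdot\nabla M_n$. With $V$ as in \eqref{mom},
$$\mathcal J(f_0)=-A\nabla n,\qquad\mathcal V(f_0)=V,\qquad\Pi(f_0)=pI,$$
$$\mathcal V(f_1)=-\kappa\nabla p+\cc Z^2,\qquad\Pi(f_1)=-\mu\,\mathbb Su+\cc\nabla^2n+\cc Z^2,$$
where $\kappa$ and $\mu$ are smooth positive functions of $n$. If $p=0$, then
$$\Pi(f_1)=\rho u\otimes u-\tfrac13\rho|u|^2I-\mu\,\mathbb Su-\mathbb K,\qquad\mathbb K=\Pi L_n^{-1}\big(v\cdot\nabla G-Q(G,G)\big).$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:coef}]
We omit the index $n$. Direct computation gives $\partial_{n_j}M=\sum_iH_{ij}\psi_iM$ and $\W(v\psi_iM)=0$. So $v\cdot\nabla M\in\ker\W$, $\mathcal J$ vanishes on $\ker L$, and $D$ is positive definite. The formulas for $Lf_0$, $\mathcal J(f_0)$ and $\Pi(f_0)$ follow, using isotropy and the fact that $G$ is odd in $v$. The identity $q=\sum_im_i(n_i\mathcal V(f_0)+\mathcal J_i(f_0))$ gives $\mathcal V(f_0)=V$.

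In $f_1$, the term containing $\nabla p$ is odd in $v$, while those containing $\nabla u$ and $\nabla^2n$ are even. Isotropy then gives the next two formulas, with
$$\kappa=\frac1{25\theta}\big\langle\m|v|^2v_1,L^{-1}(\m|v|^2v_1M)\big\rangle,\qquad\mu=\frac1\theta\big\langle\m v_1v_2,L^{-1}(\m v_1v_2M)\big\rangle .$$
These are positive because $\m|v|^2v_1$ and $\m v_1v_2$ are not collision invariants.

Now let $p=0$ and $d=u\cdot\nabla_v$, so that $f_0=-dM+G$. Since $Q$ commutes with translations in $v$, the operator $d$ is a derivation for $Q$. We apply it to $Q(M,M)=0$ and to $2Q(M,G)=v\cdot\nabla M$. This is allowed, because the difference quotients of $G$ converge by Lemma \ref{lem:L}. We obtain
$$Q(dM,dM)=\tfrac12Ld^2M,\qquad 2Q(dM,G)=LdG+(I-P)\,v\cdot d\nabla M .$$
Hence the terms of $f_1$ containing an undifferentiated $u$ add up to $(I-P)(\frac12d^2M-dG)$. As $\W G=0$, their stress is the traceless part of $\rho u\otimes u$. The remaining terms give $-\mu\,\mathbb Su-\mathbb K$.
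\end{proof}

\section{Chapman--Enskog expansion without loss of derivatives}\label{sec:CE}

Fix an admissible family, $B\ge\Lambda$ and $\lambda\in[0,1]$, and omit the index $\eps$. In this section and the next, $F\in\Y^2_\beta\cap\Y^5_{\beta/2}$ solves \eqref{BE} on $[0,T]$, and we assume on this interval that
\begin{equation}\label{boot}
\begin{gathered}
n\in\K,\qquad\|n-n_\infty\|_{H^2}\le\Lambda+1,\qquad\|f\|_{H^2X_\beta}\le\eps^{-1/2},\\
\mathcal N:=\{n-n_\infty\}_3+[n-n_\infty]_4+[\partial_tn]_2+\{q,p\}_2+[q,p]_3\le B .
\end{gathered}
\end{equation}
Constants $C_0$ may depend on an upper bound for $\Lambda$, but not on $B$. Constants $C_B$ may also depend on an upper bound for $B$. A term $o(1)$ tends to zero with $\eps$ for fixed $B$. All three are uniform in $T$.

By \eqref{boot} and Sobolev embeddings, $n$ has $C^{1/2}$ seminorm at most $CB$, so Lemma \ref{lem:slow} applies. Also $\{Z\}_2+[Z]_3\le CB$. In the variables \eqref{dec}, the local conservation laws read
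\begin{equation}\label{cons}
\begin{gathered}
(1+\tfrac35\eps p)\,\partial_tn+\mathcal V(f)\cdot\nabla n+\dv\mathcal J(f)=0,\\
\eps\partial_tq+\dv\Pi(f)=0,\qquad\tfrac35\eps\partial_tp+\dv\mathcal V(f)=0 .
\end{gathered}
\end{equation}
With $f_0$ and $f_1$ given by \eqref{f0f1}, we define remainders $r,h\in\ker\W$ by
$$f=f_0+r,\qquad r=\eps(f_1+h).$$

\begin{prop}\label{prop:CE}
Assume \eqref{boot}, let $\eps$ be small, and set $\tilde F=F-M_{n_\infty}$. With the weight $\beta$,
\begin{equation}\label{CE1}
\{f\}_2+[f]_2+\{\partial_tn\}_1\le C_BB,\qquad[r]_2=o(1).
\end{equation}
With the weight $\beta/2$,
\begin{gather}
[\tilde F]_4\le C_B,\qquad\eps[\tilde F]_5+[r]_3=o(1),\label{CE2}\\
[h]_2\le C_0\Lambda+o(1),\qquad[\mathbf 1_{t\ge\eps}\,h]_2=o(1).\label{CE3}
\end{gather}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:CE}]
\textbf{Step 1: Two derivatives.} In this step the weight is $\beta$. The fluctuation solves
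\begin{equation}\label{eqf}
\cT f=-v\cdot\nabla M_n-\eps\partial_tM_n+\eps Q(f,f).
\end{equation}
By Lemma \ref{lem:Q} and \eqref{boot}, $[\eps Q(f,f)]^-_2\le C\sqrt\eps\,[f]_2$. Lemma \ref{lem:slow}(i) therefore gives
$$[f]_2+\eps\{f\}_2\le C_0\big([Z]_2+\eps[\partial_tn]_2+\eps\Lambda\big),$$
and so $[f]_2\le C_0B$. The same inequality holds on $[0,t]$ with $\lambda$ replaced by $\lambda'=c_*\eps^{-2}$. Since $\{Z\}_2\le CB$, its right-hand side is then at most $C_0\,\eps Be^{(\lambda'-\lambda)t}$. This yields $\{f\}_2\le C_0B$. The bound on $\{\partial_tn\}_1$ follows from \eqref{cons}.

\textbf{Step 2: The highest derivatives.} From now on the weight is $\beta/2$. By Step 1, $f$ and $\tilde F$ are bounded in $L^\infty H^2X^+$, and $[\tilde F]_2\le C_B$. For $k=4,5$ we have, schematically,
$$\cT\nabla^kF=2\eps Q(f,\nabla^kF)+\sum_{0<l<k}Q(\nabla^lF,\nabla^{k-l}F).$$
Using $H^{3/4}\subset L^4$ and interpolation, each term of the sum is bounded in $L^2X^-$ by $C\|\tilde F\|_{H^2X^+}\|\tilde F\|_{H^{k-1/4}X^+}$. Hence
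\begin{equation}\label{top}
[\cT\nabla^kF]^-_0\le C_B\big([\tilde F]_{k-1/4}+\eps[\tilde F]_k\big).
\end{equation}
Let $y=[\tilde F]_4$ and $z=\eps[\tilde F]_5$. By \eqref{top} and (A3),
$$\cS_0(\nabla^4F)\le C_By+o(1),\qquad\cS_0(\eps\nabla^5F)\le C_B\eps^{1/4}(y+z)+o(1).$$
We apply Lemma \ref{lem:slow}(ii) to $\nabla^4F$. Since $\delta$ is arbitrary, we get
\begin{equation}\label{z}
z\le o(1)(1+y).
\end{equation}

The fields $n-n_\infty$, $\eps q$ and $\eps p$ are smooth functions of $\W\tilde F$ that vanish at $0$, and $\eps f=F-M_n$. Moreover, $\eps\partial_tn$ is a smooth function of $\W\tilde F$ times $\dv\W(v\tilde F)$. Moser's inequalities give
\begin{equation}\label{moser}
\eps[n-n_\infty]_5+\eps^2[f]_5+\eps^2[\partial_tn]_4\le C_Bz .
\end{equation}
Interpolating with \eqref{boot}, we obtain
\begin{equation}\label{interp}
\eps[q,p]_4+\eps[\partial_tn]_3\le C_B\sqrt z .
\end{equation}
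By \eqref{dec} it follows that $[\W\tilde F]_4\le C_B(1+\sqrt z)$. Now apply Lemma \ref{lem:slow}(i) to $\nabla^4F$, use \eqref{top}, and absorb $[\tilde F]_{15/4}$ by interpolation. This gives $y\le C_B(1+\sqrt z)$. With \eqref{z} we conclude that $y\le C_B$ and $z=o(1)$.

\textbf{Step 3: The first remainder.} By (A3) and Moser's inequality, $\eps\|n^\ini\|_{H^4}+\eps^2\|f^\ini\|_{H^4X}=o(1)$. Interpolation with (A2) gives
\begin{equation}\label{data}
\eps\|f^\ini\|_{H^3X}+\eps\|Z(0)\|_{H^3}=o(1).
\end{equation}
We have $[Q(f,f)]_3^-\le C_B[f]_3$. So Lemma \ref{lem:slow}(i), applied to \eqref{eqf} with $k=3$, and \eqref{interp} yield $[f]_3\le C_B$. Interpolating with \eqref{moser}, we get $\eps[f]_4=o(1)$. Then \eqref{cons}, \eqref{moser} and \eqref{interp} give
$$\eps[Z]_4+\eps^2[\partial_tZ]_3=o(1).$$
Next we use the product rule $\|ab\|_{H^3}\le C(\|a\|_{H^1}\|b\|_{H^4}+\|a\|_{H^3}\|b\|_{H^2})$ with $a=\partial_tn$ and $b=Z$. It shows that $\eps^2[Z\partial_tn]_3=o(1)$. Thus, for every coefficient $\cc$,
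\begin{equation}\label{cZ}
\eps[\cc Z]_4+\eps^2[\partial_t(\cc Z)]_3=o(1).
\end{equation}
Since $L_nf_0=-v\cdot\nabla M_n$, the first remainder solves
\begin{equation}\label{eqr}
\cT r=-\eps\partial_tM_n-(\eps^2\partial_t+\eps v\cdot\nabla)f_0+\eps Q(f,f).
\end{equation}
By \eqref{interp}, \eqref{data} and \eqref{cZ}, $\cS_3(r)=o(1)$. As $\W r=0$, Lemma \ref{lem:slow}(i) gives $[r]_3=o(1)$. The same argument with $k=2$ and the weight $\beta$ completes \eqref{CE1}.

\textbf{Step 4: The second remainder.} Since $f_1=\nabla(\cc Z)+\cc Z^2$, estimate \eqref{cZ} gives $\eps[f_1]_3+\eps^2[\partial_tf_1]_2=o(1)$, even with a larger weight. We have $\W h=0$ and $(I-P_n)\partial_tM_n=0$. From \eqref{eqr} and the definition of $f_1$ we deduce
\begin{align*}
P_n\cT h&=P_n\,v\cdot\nabla(r-\eps f_1),\\
(I-P_n)\cT h&=Q(f+f_0,r)-(I-P_n)\big(\eps\partial_tf_0+\eps^2\partial_tf_1+\eps v\cdot\nabla f_1\big).
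\end{align*}
The coefficients of $q$ and $p$ in $f_0$ belong to $\ker L_n$. The large derivatives $\partial_tq$ and $\partial_tp$ therefore drop out, and
$$(I-P_n)\partial_tf_0=\cc Z\partial_tn+\cc\nabla\partial_tn .$$
By \eqref{interp} and Step 3, it follows that $[\cT h]_2^-=o(1)$. By (A2) and \eqref{data}, $\eps h(0)=r(0)-\eps f_1(0)$ has norm at most $C_0\Lambda+o(1)$ in $H^2X$. For $k=2$, the constant in Lemma \ref{lem:slow}(i) depends only on $\sup_t\|n\|_{H^2}$, and so not on $B$. This proves the first bound in \eqref{CE3}.

For the second, apply the same lemma to $\min(1,t/\eps)\,h$. This function vanishes at $t=0$, and the cutoff adds a source of size at most $\eps[h]_2$.
\end{proof}

\section{Uniform bounds and exponential decay}\label{sec:fluid}

We insert the expansion of $f$ into \eqref{cons} and use Lemma \ref{lem:coef} and \eqref{CE2}. This gives
\begin{align}
&\partial_tn+V\cdot\nabla n-\dv(A\nabla n)=g_0,\qquad[g_0]_2=o(1),\label{eqn}\\
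&\partial_tq+\eps^{-1}\nabla p+\dv\Pi(f_1+h)=0.\label{eqq}
\end{align}
The singular term in the equation for $p$ involves $V=q/\rho+\cc\nabla n$, not $u$. We therefore take $V$ as the unknown. With $\mathbb AV=\rho^{-1}\dv(\mu\,\mathbb SV)$,
\begin{equation}\label{ac}
\partial_tV+\frac1{\eps\rho}\nabla p-\mathbb AV=g_1,\qquad\frac35\partial_tp+\frac1\eps\dv V-\dv(\kappa\nabla p)=g_2 .
\end{equation}
The source $g=(g_1,g_2)$ has the form
\begin{equation}\label{g}
g=\cc\nabla^3n+\cc\nabla\partial_tn+\cc\nabla\big(\Pi(h),\mathcal V(h)\big)+\cc\,(Z\nabla Z+Z^3+Z\partial_tn).
\end{equation}
The linear part of this system is triangular: we can estimate $n$ first, and then $(V,p)$.

\begin{prop}\label{prop:fluid}
There is $\lambda>0$, independent of $B$, such that \eqref{boot} implies
$$\mathcal N^2\le C_0\Lambda^2+C_BB^3\min(1,\sqrt T)+o(1).$$
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:fluid}]
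Let $\Xi$ denote any quantity bounded by $C_BB^3\min(1,\sqrt T)+o(1)$. We have $[Z]_2\le CB\min(1,\sqrt T)$. By \eqref{boot} and \eqref{CE1},
\begin{equation}\label{Xi}
\int_0^Te^{2\lambda t}\big(\|Z\|_{H^2}^2+\|\partial_tn\|_{H^1}^2+\|\partial_tn\|_{H^2}\big)\|Z\|_{H^2}^2\,dt\le\Xi .
\end{equation}
All nonlinear terms below are of this type. Multiplication by a coefficient $\cc$ has norm at most $C_0$ on $H^s$ for $|s|\le2$.

\textbf{Step 1: The densities.} Let $y=\partial^\alpha n$ with $|\alpha|=2$. By \eqref{eqn}, $\partial_ty-A\Delta y=\tilde g$, where $\|\tilde g\|_{L^2}\le C_B\|Z\|_{H^2}^2+\|g_0\|_{H^2}$. Since $HA$ is positive definite,
\begin{multline*}
\frac d{dt}\sum_k\int H\partial_ky\cdot\partial_ky+c\|\Delta y\|_{L^2}^2\\
\le C\|\tilde g\|_{L^2}^2+C\big(\|\nabla n\|_{L^\infty}^2+\|\partial_tn\|_{L^\infty}\big)\|\nabla y\|_{L^2}^2 .
\end{multline*}
Multiply by $e^{2\lambda t}$ and integrate. For small $\lambda$, Poincar\'e's inequality absorbs the derivative of the weight. Conservation of mass gives $|\int n\,dx-n_\infty|\le C\eps\|p\|_{L^2}$, and \eqref{eqn} controls $\partial_tn$. Hence
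\begin{equation}\label{estn}
\{n-n_\infty\}_3^2+[n-n_\infty]_4^2+[\partial_tn]_2^2\le C_0\Lambda^2+\Xi .
\end{equation}
By \eqref{g}, \eqref{CE3} and \eqref{Xi}, it follows that $[g]_1^2\le C_0\Lambda^2+\Xi$.

\textbf{Step 2: The acoustic energy.} Test \eqref{ac} with $(\rho V,p)$. The singular terms cancel. Pointwise, $\mathbb SV:\nabla V=\frac12|\mathbb SV|^2$, and on the torus $\int\mathbb SV:\nabla V\ge\int|\nabla V|^2$. Thus
\begin{multline}\label{acen}
\frac d{dt}\int\big(\rho|V|^2+\tfrac35p^2\big)+c\|\nabla(V,p)\|_{L^2}^2\\
\le C\|\partial_tn\|_{L^\infty}\|V\|_{L^2}^2+C_0\|g\|_{H^{-1}}\|(V,p)\|_{H^1}.
\end{multline}
By (A1), $p$ and $q$ have zero mean. So $\|(V,p)\|_{L^2}\le C(\|\nabla(V,p)\|_{L^2}+\|\nabla n\|_{L^2})$. For small $\lambda$ we deduce
\begin{equation}\label{low}
\{V,p\}_0^2+[V,p]_1^2\le C_0\Lambda^2+\Xi .
\end{equation}

\textbf{Step 3: Two more derivatives.} Ordinary derivatives do not commute with $\eps^{-1}\rho^{-1}\nabla$. We use instead
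$$\Delta_\rho p=\dv(\rho^{-1}\nabla p),\qquad\mathbb DV=\rho^{-1}\nabla\dv V-\curl\big(\rho^{-2}\curl(\rho V)\big).$$
They satisfy
$$\mathbb D(\rho^{-1}\nabla p)=\rho^{-1}\nabla\Delta_\rho p,\qquad\dv\mathbb DV=\Delta_\rho\dv V .$$
Both have the scalar principal part $\rho^{-1}\Delta$, and both map $H^1$ to $H^{-1}$ with norm at most $C_0$. Hence $(V^*,p^*)=(\mathbb DV,\Delta_\rho p)$ solves \eqref{ac} with a new source $g^*$. It consists of $(\mathbb Dg_1,\Delta_\rho g_2)$ and of the commutators with $\partial_t$, $\mathbb A$ and $\dv(\kappa\nabla\,\cdot)$.

Since the principal parts are scalar, these commutators are sums of terms $a_l\nabla^l(V,p)$ with $l\le3$. In the spatial commutators, $a_l$ carries $4-l$ derivatives of $n$ in total. In the commutator with $\partial_t$, it carries one time derivative and $2-l$ space derivatives. In both cases $\|a_l\|_{H^{l-1}}\le C_B(\|\nabla n\|_{H^2}+\|\partial_tn\|_{H^1})$. As $H^{l-1}\cdot H^{2-l}\subset H^{-1}$, estimate \eqref{Xi} gives $[g^*]_{-1}^2\le C_0[g]_1^2+\Xi$. Applying \eqref{acen} to $(V^*,p^*)$, we find
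$$\{V^*,p^*\}_0^2+[V^*,p^*]_1^2\le C_0\big(\Lambda^2+[V,p]_2^2\big)+\Xi .$$

The difference $(V^*,p^*)-\rho^{-1}\Delta(V,p)$ is bounded in $L^2$ by $C_0\|(V,p)\|_{H^{7/4}}$, and in $H^1$ by $C_B\|Z\|_{H^2}^2$. Interpolation and \eqref{low} now yield
$$\{V,p\}_2^2+[V,p]_3^2\le C_0\Lambda^2+\Xi .$$
Finally, $q=\rho V+\cc\nabla n$. Its $H^2$ norm is at most $C_0\|(V,\nabla n)\|_{H^2}$, and its $H^3$ norm is at most $C_0\|(V,\nabla n)\|_{H^3}+C_B\|Z\|_{H^2}^2$. With \eqref{estn}, this concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Take $C_0\ge1$ as in Proposition \ref{prop:fluid}, large enough that $\mathcal N^2\le C_0\Lambda^2$ when $T=0$. Set $B=2\sqrt{C_0}\,\Lambda$. We choose $T$ so that $C_BB\sqrt T\le\frac14$. Under \eqref{boot} we have $\|n(t)-n^\ini\|_{H^2}\le B\sqrt T$. Reducing $T$, we may therefore assume that $n$ stays in the interior of $\K$ and that $\|n-n_\infty\|_{H^2}<\Lambda+1$.

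Let $\eps$ be small, and suppose that \eqref{boot} holds on a subinterval $[0,T_1]$. Propositions \ref{prop:CE} and \ref{prop:fluid} give $\{f\}_2\le C_BB<\eps^{-1/2}$ and $\mathcal N^2\le\frac34B^2$. So every condition in \eqref{boot} holds strictly. Lemma \ref{lem:local} provides a local solution, and extends it by a fixed amount of time as long as \eqref{boot} holds. By continuity, the solution exists and satisfies \eqref{boot} on $[0,T]$, which gives \eqref{mainbound}. Uniqueness and non-negativity also follow from Lemma \ref{lem:local}.

For $\Lambda\le1$, the constants $C_0$, $C_B$ and $\lambda$ can be chosen independently of $\Lambda$. If $\Lambda$ is small, then $C_BB\le\frac14$, and the bound $\|n-n_\infty\|_{H^3}\le B$ keeps the first two conditions in \eqref{boot} strict. The argument then applies for every $T$, with a threshold on $\eps$ that does not depend on $T$.
\end{proof}

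\section{The diffusion limit}\label{sec:limit}

\begin{proof}[Proof of Theorem \ref{theo:limit}]
\textbf{Step 1: General data.} We use \eqref{boot} and the Aubin--Lions lemma. Along a subsequence, $n_\eps\to n$ in $CH^2\cap L^2H^3$ and $(V_\eps,p_\eps)\rightharpoonup(V,p)$ in $L^2H^3$. Multiplying \eqref{eqq} and the second equation of \eqref{ac} by $\eps$, we get $\nabla p=0$ and $\dv V=0$. Since $p$ has zero mean, it vanishes. Equation \eqref{eqn} passes to the limit and gives \eqref{diff}. The convergence of $F_\eps$ and of the fluxes follows from \eqref{CE1} and Lemma \ref{lem:coef}. This proves (i).

\textbf{Step 2: Well-prepared data produce no sound.} Write
$$V_\eps=\bar V_\eps+w_\eps,\qquad w_\eps=\rho_\eps^{-1}\nabla\Delta_{\rho_\eps}^{-1}\dv V_\eps,$$
so that $\dv\bar V_\eps=0$. By elliptic regularity, both parts are bounded in $L^\infty H^2$. The projection $V_\eps\mapsto\bar V_\eps$ annihilates $\rho_\eps^{-1}\nabla p_\eps$, and its time derivative has norm at most $C\|\partial_tn_\eps\|_{L^\infty}$ on $L^2$. By \eqref{ac}, $\partial_t\bar V_\eps$ is therefore bounded in $L^2L^2$. Any weak limit $w$ of $w_\eps$ is divergence free with $\rho w$ a gradient, and so vanishes. Hence $\bar V_\eps\to V$ in $CH^1$.

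The pair $(w_\eps,p_\eps)$ solves \eqref{ac} with source $g+(\mathbb A\bar V_\eps-\partial_t\bar V_\eps,0)$. The term $\partial_t\bar V_\eps$ is orthogonal to the gradient $\rho_\eps w_\eps$, so it does not contribute to the energy identity. In \eqref{g}, we replace $\partial_tn_\eps$ using \eqref{eqn}, and then replace $V_\eps$ by $\bar V_\eps+w_\eps$. The rest of the source becomes $\bar g+g'+g''$, where:
\begin{itemize}
\item $\bar g$ involves only $n_\eps$ and $\bar V_\eps$, and converges strongly in $L^2H^{-1}$;
\item $\|g'\|_{H^{-1}}\le C\|(w_\eps,p_\eps)\|_{L^2}$;
\item $g''$ contains $g_0$ and $h$, and tends to zero in $L^1L^2$ by \eqref{CE3}.
\end{itemize}
Since $(w_\eps,p_\eps)\rightharpoonup0$ in $L^2H^1$, the contribution of $\bar g$ to the energy identity on $[0,t]$ tends to zero, uniformly in $t$. The initial energy tends to zero by assumption. Gronwall's lemma gives $(w_\eps,p_\eps)\to0$ in $CL^2$.

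It follows that $Z_\eps$ converges in $CL^2$, and by interpolation in $L^2H^2$. We test \eqref{eqq} with divergence-free fields and use \eqref{CE3} and the last formula of Lemma \ref{lem:coef}. This gives \eqref{mom}.

\textbf{Step 3: Uniqueness of strong solutions.} A strong solution satisfies the first equation of \eqref{ac}, with a Lagrange multiplier in place of $p/\eps$ and with $p=h=0$ in \eqref{g}. In particular $\partial_tV\in L^\infty L^2$ and $\partial_tn\in L^\infty H^1\cap L^2H^2$. Let $(\dot n,\dot V)$ be the difference of two strong solutions, and let $e=\|\dot n\|_{H^1}+\|\dot V\|_{L^2}$. With the coefficients of the first solution, Sobolev embeddings give
\begin{align*}
\|\partial_t\dot n-A\Delta\dot n\|_{L^2}&\le Ce,\\
\|\rho\partial_t\dot V+\nabla\dot\varpi-\dv(\mu\,\mathbb S\dot V)\|_{H^{-1}}&\le C\big(e+\|\Delta\dot n\|_{L^2}\big).
\end{align*}
Consider $\int\rho|\dot V|^2+C_1\int\big(|\dot n|^2+\sum_kH\partial_k\dot n\cdot\partial_k\dot n\big)$. For large $C_1$, its derivative is at most $C(1+\|\partial_tn\|_{L^\infty})e^2$. So $e=0$ if the data agree. Consequently, the whole family converges on $[0,T]$.

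\textbf{Step 4: Continuation.} Suppose that the strong solution exists on $[0,T']$, and consider any sequence $\eps\to0$. By \eqref{CE1}, \eqref{CE2} and Step 2, along a subsequence and for almost every $t_0\le T$,
\begin{gather*}
\|(Z_\eps-Z)(t_0)\|_{H^2}+\|r_\eps(t_0)\|_{H^2X_\beta}\to0,\\
\eps\|F_\eps(t_0)\|_{H^4X_{\beta/2}}+\eps^2\|F_\eps(t_0)\|_{H^5X_{\beta/2}}\to0 .
\end{gather*}
So the $F_\eps(t_0)$ form a well-prepared $(\K_0',\Lambda')$-admissible family. Here $\K_0'$ is a compact neighbourhood of the range of $n$, and $\Lambda'$ is any number larger than $C\|(V,\nabla n)(t_0)\|_{H^2}$. Both can be fixed on $[0,T']$. We may thus restart with a time step that does not shrink, and we reach $T'$ in finitely many steps. Since the sequence was arbitrary, (ii) follows.

In case (iii), we restart at a time so large that $\K_0'$ can be a fixed neighbourhood of $\int n^\ini dx$ and $\Lambda'\le\Lambda_0$. The global part of Theorem \ref{theo:main} then applies.
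\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
When $\gamma=0$, averaging $v'-v$ over $\sigma$ gives
\begin{equation}\label{drag}
\int m_iv\,Q_{ij}(F_i,F_j)\,dv=k_{ij}\Big(\int F_i\int vF_j-\int F_j\int vF_i\Big).
\end{equation}
Taking the momentum of species $i$ in $2Q(M_n,f_0)=v\cdot\nabla M_n$, we obtain
$$\nabla(\theta n_i)=\sum_jk_{ij}(n_i\Gamma_j-n_j\Gamma_i).$$

It remains to show that $\theta\equiv1$. Let $\mathcal U=\{(a_i\cdot v\,M_{n,i})_i:\ a_i\in\R^3\}$. By \eqref{drag}, $L_n$ preserves the orthogonal complement of $\mathcal U$ in $L^2(M_n^{-1})$. Being self-adjoint, it also preserves $\mathcal U$, and so does $L_n^{-1}$. With $\psi=\sum_i\psi_i$, we have
$$\langle v\psi,\mathcal U\rangle=0,\qquad v\cdot\nabla M_n-\tfrac52\theta\,(v\cdot\nabla\theta^{-1})\,\psi M_n\in\mathcal U .$$
Hence $\sum_i(A\nabla n)_i=\frac52\theta\big(\sum_{i,j}D_{ij}\big)\nabla\theta^{-1}$. Summing \eqref{diff} over the species, we see that $\theta^{-1}-1$ solves a linear advection--diffusion equation with zero data. So $\theta\equiv1$ and $\sum_i\Gamma_i=V$.

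In the planar case, uniqueness shows that $F_\eps$ does not depend on $(x_2,x_3)$. It is also invariant under $v_2\mapsto-v_2$, under $v_3\mapsto-v_3$, and under $(x_1,v_1)\mapsto(-x_1,-v_1)$. So $V=(V_1(t,x_1),0,0)$ with $V_1$ odd in $x_1$, and $\dv V=0$ forces $V=0$. The estimate for $\dot n$ in Step 3 shows that the limit is unique.
\end{proof}

\appendix
\section{The Cauchy problem at fixed Knudsen number}\label{app}

\begin{lemma}\label{lem:local}
For every $B$ there is $c_0>0$, and for every $\eps\in(0,1]$ a time $\tau>0$, with the following property. Let $n:\T^3\to\K$ satisfy $\|n\|_{H^3}\le B$. Let $F^\ini\in H^5X_{\beta/2}$ satisfy $\|F^\ini-M_n\|_{H^2X_\beta}\le c_0$. Then \eqref{BE} has a unique solution in $\Y^2_\beta$ on $[0,\tau]$. It belongs to $\Y^5_{\beta/2}$, and it is non-negative if $F^\ini$ is.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:local}]
We mollify $n$, at the cost of doubling $c_0$, and rescale time by $\eps^2$. Consider the linear equation
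$$(\partial_t+\eps v\cdot\nabla+\nu_n-sK_n)R=S,\qquad s\in[0,1],$$
on an interval of length at most one. Inequality \eqref{Garding} holds for $\nu_n-sK_n$. Differentiating in $x$ and interpolating the commutators, we get
$$\|R\|_{\Y^k}\le C\big(\|R(0)\|_{H^kX}+\|S\|_{L^2H^kX^-}\big)+C(\|n\|_{H^k})\|R\|_{\Y^0},\qquad k=2,5 .$$
The first constant depends only on $\K$. For $k=0$ the same bound holds without the last term. The equation is solved by characteristics when $s=0$, and hence for $s=1$ by the method of continuity.

The function $R=F-M_n$ must solve this equation with $s=1$ and $S=Q(R,R)-\eps v\cdot\nabla M_n$. By Lemma \ref{lem:Q}, the Picard iterates converge in a small ball of $\Y^2_\beta$ if $c_0$ and $\tau$ are small. They stay bounded in $\Y^5_{\beta/2}$, because
$$\|Q(R,R)\|_{H^5X^-_{\beta/2}}\le C\|R\|_{H^2X_\beta}\|R\|_{H^5X^+_{\beta/2}} .$$
The linear theory then shows that the limit lies in $\Y^5_{\beta/2}$.

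Let $M_n+R'$ be another solution in $\Y^2_\beta$. By continuity, $R'$ is small in $H^2X$ shortly after any time at which it equals $R$. The difference $U=R-R'$ has source $Q(R+R',U)$. Lemma \ref{lem:Q} and \eqref{Garding} give
$$\frac d{dt}\|U\|_{L^2X}^2\le C\big(1+\|R+R'\|^2_{H^2X^+}\big)\|U\|_{L^2X}^2 ,$$
and uniqueness follows.

Finally, let $U=\max(-F,0)$, and let $Q^+$ be the gain part of $Q$. Then
$$-Q^+(F,F)\le2Q^+(M_n,U)+2Q^+(|R|,U).$$
The operator $2Q^+(M_n,\cdot)$ differs from $K_n$ by a Hilbert--Schmidt operator, so it is compact from $X^+$ to $X^-$. The collision frequency of $F$ is at least $\nu_n/2$. Testing the equation with $U$ gives the same differential inequality, with $R$ in place of $R+R'$. Hence $U=0$ if $U(0)=0$.
\end{proof}

\end{document}
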